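\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ass}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}

\title{Effective conductivity of strongly disordered networks
in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the effective conductivity of $\bZ^d$, $d\ge 11$, with independent
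and identically distributed conductances. We bound it from above by an
explicit integral of the law of one conductance, with a constant that depends
only on $d$. For every bounded law the bound is sharp up to a logarithmic
factor, and for three classical models it is sharp up to a constant. This
determines the prefactor in the critical path analysis of Ambegaokar, Halperin
and Langer, the non-universal conductivity exponents, and the behaviour of a
two-phase composite throughout its critical region, including the exponent
$s=0$.\\
{\it Key Words}: Random conductance model \,-\, Effective conductivity \,-\,
Critical path analysis \,-\, High-dimensional percolation\\
{\it Running Head}: Conductivity of strongly disordered networks
\end{abstract}

\section{Introduction and Main results}
\subsection{Introduction}

Much is now known about random walk on percolation clusters in high
dimensions. At the critical point $p_c$ the walk is subdiffusive, with
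spectral dimension $4/3$ (\cite{KN09}), and the exponent with which the
diffusivity vanishes as $p\downarrow p_c$ was recently obtained in \cite{GHL}.
In these works all open bonds have the same conductance. In the networks that
describe hopping conduction, porous rocks and composites, the conductances
range over many orders of magnitude, and far less has been proved.

Give the bonds of $\bZ^d$ independent conductances with the law of a random
variable $a$, and let $\sigma$ be the effective conductivity (defined in
\eqref{e:sigma}). There are three classical predictions about $\sigma$. In
them, $\nu$ is the correlation length exponent of percolation and $t_0$ is the
conductivity exponent for unit conductances.

\smallskip\noindent
(A) {\sl Critical path analysis.} Let $a=e^{-\lam U}$ with $\lam$ large, and
let $\bP(U\le u_c)=p_c$. Ambegaokar, Halperin and Langer \cite{AHL} argued
that the conductance $e^{-\lam u_c}$ governs $\sigma$. The refined prediction
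is $\sigma\approx\lam^{-(d-2)\nu}e^{-\lam u_c}$ (\cite{LD,TH}).

\smallskip\noindent
(B) {\sl Non-universality.} Let $\bP(a>0)=p$, and let $\bP(0<a\le v)$ be of
order $v^\gamma$ for small $v$. It is predicted that
$\sigma\approx(p-p_c)^t$ with $t=\max\{t_0,(d-2)\nu+1/\gamma\}$
(\cite{KS,HFS,MGM}).

\smallskip\noindent
(C) {\sl Two-phase composites.} Let $a=1$ with probability $p$, and
$a=\mu\ll1$ otherwise. Below $p_c$ one expects
$\sigma\approx\mu(p_c-p)^{-s}$, with a crossover to $(p-p_c)^{t_0}$ above
$p_c$ (\cite{ES}). Mean-field theory gives $s=0$ and $t_0=3$ (\cite{St}).

\smallskip\noindent
For $d>6$, the quantity $(d-2)\nu$ should be replaced by $2$, its value at
$d=6$. On the rigorous side, the exponential rate in (A) is known in models of
this type (\cite{GK,Fa}), and inequalities for $t_0$ are given in \cite{CC}.
As far as we know, neither the prefactor in (A), nor the non-universal exponent
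in (B), nor the exponent $s$ has been determined in any dimension $d\ge3$. The
purpose of this paper is to determine all three in high dimensions.

The heuristic below resembles the principle of Kumagai and Misumi \cite{KM}, who
extended \cite{BJKS}: on a strongly recurrent random graph, the time needed to
leave a region is its volume times its resistance. Consider all scales
of conductance at once. Heuristically, the clusters that carry current with
resistance $1/g$ look like the large clusters of percolation at some distance
$\delta$ from $p_c$. They have volume $\delta^{-2}$ and diameter
$\delta^{-1/2}$, and they contain a fraction $\delta$ of the sites. The walk
leaves one of them in time $\delta^{-2}g^{-1}$, so they contribute
$\delta\cdot\delta^{-1}\cdot g\delta^2=g\delta^2$ to the diffusion constant.
This is the reciprocal of volume times resistance. The right value of $\delta$
turns out to be $\bE\sqrt{a/(a+g)}-p_c$, and summing over dyadic $g$ suggests
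\begin{equation}\label{e:formula}
\sigma\asymp\int_0^\infty\Big(\bE\sqrt{\frac a{a+g}}-p_c\Big)_+^2\,dg .
\end{equation}
We prove the upper bound in \eqref{e:formula} for every bounded law, and the
lower bound up to a logarithmic factor (Theorem~\ref{t:main}). For the models
(A), (B) and (C) we remove the logarithm
(Theorems~\ref{t:ahl}--\ref{t:two}). We have not been able to remove it for
all laws, and our methods say nothing about $d\le6$.

The main new ingredient is the test function behind the upper bound. It is
built by merging clusters in order of decreasing conductance, and freezing each
one at the length suggested above. One of our two lower bounds uses the
polarization method of Hashin and Shtrikman \cite{HS}. The other combines the
variational argument of \cite{HFS,TH} with the estimate
$\sigma\ge c(p-p_c)^3$ for unit conductances. That case is the subject of
\cite{GHL}, and we claim no novelty for it or for the crossing estimate behind
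it (Proposition~\ref{p:cross}). We include a proof so that the paper is
self-contained. It draws on the sprinkling arguments of \cite{ACCFR,GM,DERST},
the boundary sums of \cite{DT}, and the comparison of flows with conductivity
in \cite{CC}. For the role of capacities in high-dimensional percolation, see
\cite{ASS}.

The next subsection gives the framework and states the general results.
Section~2 applies them to (A), (B) and (C), and Section~3 contains their
proofs.

\subsection{Framework and Main results}

We consider $\bZ^d$ with nearest-neighbour bonds and unit vectors
$\mathbf e_1,\dots,\mathbf e_d$. Write $|x|=\max_i|x_i|$, $\br x=|x|\vee1$ and
$\Lam_n=\{x:|x|\le n\}$. For a function $u$ and a bond
$e=\{x,x+\mathbf e_i\}$, let $\nabla_eu=u(x+\mathbf e_i)-u(x)$.

Let $(a_e)$ be independent copies of a bounded random variable $a\ge0$. A
\emph{stationary field} is a family $f=(f(x))_{x\in\bZ^d}$, where $f(x)$ is a
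fixed bounded measurable function of the environment seen from $x$. Put
$u_f(x)=x_1+f(x)$ and
\begin{equation}\label{e:sigma}
\Ecal(f)=\sum_{i=1}^d\bE\big[a_{\{0,\mathbf e_i\}}
(\nabla_{\{0,\mathbf e_i\}}u_f)^2\big],\qquad \sigma=\inf_f\Ecal(f).
\end{equation}
By Jensen's inequality, $\sigma$ does not change if $f$ may also depend on
additional stationary randomness. Hence $\sigma$ is monotone in the law of $a$
for the stochastic order. If $a>0$ almost surely, the random walk that crosses
$e$ at rate $a_e$ scales to a Brownian motion with covariance $2\sigma$ times
the identity (\cite{DFGW}). Our results therefore also give the diffusion
constant of this walk.

Let $\bP_p$ be Bernoulli bond percolation, $\tau_p(x)=\bP_p(0\lr x)$ and
$\tau=\tau_{p_c}$. We make the following assumption throughout.

\begin{ass}\label{a:T}
$d>6$, and there are $c,C>0$ such that
$c\br x^{2-d}\le\tau(x)\le C\br x^{2-d}$ for all $x$.
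\end{ass}

It holds for every $d\ge11$ (\cite{Ha,FH}). Define
\begin{equation}\label{e:I}
\phi(g)=\bE\sqrt{\frac a{a+g}}-p_c,\qquad
I=\int_0^\infty\phi(g)_+^2\,dg,\qquad
g_*=\sup\{g>0:\phi(g)>0\}.
\end{equation}
The function $\phi$ is non-increasing, and $\phi(g)\le0$ for
$g\ge p_c^{-2}\|a\|_\infty$.

\begin{theorem}\label{t:main}
There exist $c_1,c_2,c_3\in(0,\infty)$, depending only on $d$, such that the
following hold for every bounded law of $a$.\\
(I) $\sigma\le c_1I$.\\
(II) Let $\vartheta:[0,\infty)\to[0,1]$ be measurable, with $\vartheta(0)=0$
and $\bE\vartheta(a)>p_c$. Then
\[
\sigma\ge c_2\,\frac{(\bE\vartheta(a)-p_c)^3}{\bE[\vartheta(a)/a;\,a>0]}.
\]
(III) If $I>0$, then $\sigma\ge c_3I/\log^3(2+g_*/I)$.
\end{theorem}

Part (II) uses only currents that run along an infinite cluster of good
conductors. Finite clusters in a poorly conducting matrix also contribute, and
the next result measures this.

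\begin{prop}\label{p:pol}
There exists $c_4>0$, depending only on $d$, with the following property. If
$\mu\in(0,1]$, $p\in[0,1]$, and $a$ equals $1$ with probability $p$ and $\mu$
otherwise, then
\[
\sigma\ge c_4\,\mu\log\frac3{\mu+(p_c-p)_+}.
\]
\end{prop}

\section{Application: Three models of strong disorder}

We write $A\asymp B$ if $A/B$ is bounded above and below by positive
constants. We use the elementary inequality
\begin{equation}\label{e:elem}
1-(1+x)^{-1/2}\ge\tfrac14(x\wedge1),\qquad x\ge0.
\end{equation}
We begin with critical path analysis.

\begin{theorem}\label{t:ahl}
Let $U\ge0$ have a bounded density, which is bounded away from zero near a
point $u_c$ with $\bP(U\le u_c)=p_c$. If $a=e^{-\lam U}$, then
\[
\sigma\asymp\lam^{-2}e^{-\lam u_c}\qquad\text{as }\lam\to\infty.
\]
\end{theorem}

\proof
Let the density be at most $B$ everywhere and at least $b>0$ near $u_c$. In
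Theorem~\ref{t:main}(II) take $\vartheta=1_{[v,\infty)}$ with
$v=e^{-\lam u_c-1}$. For large $\lam$ we have
$\bE\vartheta(a)-p_c\ge b/\lam$ and
$\bE[\vartheta(a)/a]\le eBe^{\lam u_c}/\lam$. This gives the lower bound.

For the upper bound put $g=e^{z-\lam u_c}$, so that
$g/a=e^{z+\lam(U-u_c)}$ and
\[
\phi(g)=\bE\big[(1+g/a)^{-1/2};U>u_c\big]
-\bE\big[1-(1+g/a)^{-1/2};U\le u_c\big].
\]
The first term is at most $B\int_0^\infty 1\wedge e^{-(z+\lam v)/2}\,dv$. This
equals $B(2+|z|)/\lam$ if $z\le0$, and $2Be^{-z/2}/\lam$ if $z\ge0$. If
$z\ge1$, then \eqref{e:elem} on the event $\{u_c-1/\lam\le U\le u_c\}$ shows
that the second term is at least $b/(4\lam)$. So $\phi(g)\le0$ for $z\ge z_0$,
where $z_0$ depends only on $B/b$. Hence
\[
I\le B^2\lam^{-2}e^{-\lam u_c}\int_{-\infty}^{z_0}(2+|z|)^2e^z\,dz,
\]
and Theorem~\ref{t:main}(I) applies.
\qed

\bigskip
Next we consider a diluted network with many weak bonds.

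\begin{theorem}\label{t:hfs}
Fix $\gamma>0$, and let $\bP(V\le v)=v^\gamma$ for $0\le v\le1$. Let $a$ have
the law of $V$ with probability $p$, and let $a=0$ otherwise. Then, as
$\eps=p-p_c\downarrow0$,
\[
\sigma\asymp
\begin{cases}
\eps^3&\text{if }\gamma>1,\\
\eps^3/\log(1/\eps)&\text{if }\gamma=1,\\
\eps^{2+1/\gamma}&\text{if }\gamma<1.
\end{cases}
\]
\end{theorem}

\proof
Take $\vartheta=1_{[v,\infty)}$ with $v^\gamma=\eps/2$. Then
$\bE\vartheta(a)\ge p_c+\eps/2$. In the three cases,
$\bE[\vartheta(a)/a;a>0]$ is of order $1$, $\log(1/\eps)$ and
$\eps^{1-1/\gamma}$ respectively. Theorem~\ref{t:main}(II) gives the lower
bounds.

By \eqref{e:elem}, $\phi(g)\le\eps-\frac{p_c}4\bE[1\wedge(g/V)]$. For
$g\le1/2$ the last expectation is of order $g$, $g\log(1/g)$ and $g^\gamma$
respectively. So $g_*$ is at most a constant times $\eps$,
$\eps/\log(1/\eps)$ and $\eps^{1/\gamma}$. Since $I\le\eps^2g_*$, the upper
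bounds follow from Theorem~\ref{t:main}(I).
\qed

\bigskip
For the two-phase composite we obtain a single formula for all values of the
parameters.

\begin{theorem}\label{t:two}
Let $a=1$ with probability $p$, and $a=\mu$ otherwise. Uniformly in
$p\in[0,1]$ and $\mu\in(0,1]$,
\[
\sigma\asymp(p-p_c)_+^3+\mu\log\frac3{\mu+(p_c-p)_+}.
\]
\end{theorem}

\proof
The lower bound follows from Proposition~\ref{p:pol} and from
Theorem~\ref{t:main}(II) with $\vartheta=1_{\{1\}}$. For the upper bound we
may assume $p\ge p_c/2$, by monotonicity. Only $g\le p_c^{-2}$ contributes to
$I$. For such $g$, \eqref{e:elem} gives a constant $c>0$ with
\[
\phi(g)\le\big[(p-p_c)_+-cg\big]
+\big[1\wedge\sqrt{\mu/g}-cg-(p_c-p)_+\big].
\]
The squared positive part of the first bracket has integral at most
$C(p-p_c)_+^3$. The second bracket is positive only if $g^3\le\mu/c^2$ and
$g(p_c-p)_+^2\le\mu$. Together these imply
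$g\le G:=C\mu\,(\mu+(p_c-p)_+)^{-2}$. Its contribution is therefore at most
$\int_0^G1\wedge(\mu/g)\,dg\le\mu(1+\log_+(G/\mu))$. Now apply
Theorem~\ref{t:main}(I).
\qed

\begin{rem}
(1) As $\mu\downarrow0$, the ratio $\sigma/\mu$ increases to the conductivity
of a mixture of superconductors and unit resistors. For $p<p_c$,
Theorem~\ref{t:two} shows that this limit is of order $\log(3/(p_c-p))$. Thus
$s=0$, and the divergence is logarithmic.

(2) At $p=p_c$, Theorem~\ref{t:two} gives $\sigma\asymp\mu\log(3/\mu)$, while
no choice of $\vartheta$ in Theorem~\ref{t:main}(II) gives more than $C\mu$.
So critical path analysis is not always correct up to a constant factor. We
expect that \eqref{e:formula} always is.
\end{rem}

\section{Proof of the main results}

Section~\ref{s:perc} contains estimates for Bernoulli percolation. We prove
Theorem~\ref{t:main}(I) in Section~\ref{s:upper}, parts (II) and (III) in
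Section~\ref{s:lower}, and Proposition~\ref{p:pol} in Section~\ref{s:pol}. The
constants $c,C$ depend only on $d$ and may change from line to line.

\subsection{Estimates for near-critical percolation}\label{s:perc}

The \emph{size} of a set of sites is one plus its diameter for $|\cdot|$. Let
$\Kcal(0)$ be the cluster of $0$, let $\pi_p(s)$ be the $\bP_p$-probability
that it has size at least $s$, and let $\chi(p)=\sum_x\tau_p(x)$. We write
$\dist$ for the graph distance along open bonds. The following facts are known
under Assumption~\ref{a:T}.

\smallskip\noindent
(F1) $\pi_p(s)\le Cs^{-2}\exp(-c(p_c-p)^{1/2}s)$ for $p\le p_c$ and $s>0$
(\cite{KN11}, \cite[Theorem 1.2]{HMS}).

\smallskip\noindent
(F2) Consider percolation with parameter $p_c$ on any subgraph of $\bZ^d$. The
probability that $\dist(0,x)=r$ for some $x$ is at most $C/r$ (\cite{KN09}).

\smallskip\noindent
(F3) $\chi(p)\le C/(p_c-p)$ for $p<p_c$, and
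$\bE_p|\Kcal(0)|^4\le15\chi(p)^7$. The probability that three or four given
sites are connected is at most the sum, over binary trees with these leaves
and over the positions of the inner vertices, of the product of $\tau_p$ along
the edges of the tree (\cite{AN}).

\smallskip\noindent
We use the BK inequality, and its extension to arbitrary events in a finite
product space (the BKR inequality, \cite{Re}). Applied to the sites of a
geodesic, it gives
\begin{equation}\label{e:geo}
\bE_p[1+\dist(0,x);\,0\lr x]\le(\tau_p*\tau_p)(x).
\end{equation}
We also use the bound
$\br\cdot^{\alpha-d}*\br\cdot^{\beta-d}\le C\br\cdot^{\alpha+\beta-d}$, valid
for $\alpha,\beta>0$ with $\alpha+\beta<d$. In particular
$\tau*\tau\le C\br\cdot^{4-d}$, and $\tau*\tau*\tau$ is bounded.

\begin{lemma}\label{l:near}
Let $\delta\in(0,1]$ and $p\le p_c+\delta$.\\
(a) $\pi_p(s)\le C(\delta+s^{-2})$ for all $s>0$.\\
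(b) Let $n\ge6/\delta$. The $\bP_p$-probability that each of $x$ and $y$ is
connected to a site at distance at least $n$ from itself is at most
$C\delta^2+C\delta\br{x-y}^{4-d}$.\\
(c) There exist $c_5,C_5>0$ such that, if $L\ge1$ and $\delta\le c_5L^{-2}$,
then
\[
\sum_z\bP_p(0\lr z\text{ in }\Lam_L)\le C_5L^2.
\]
\end{lemma}

\proof
We may assume that $p=p_c+\delta\le1$. Put $r=\lceil1/\delta\rceil$, and
obtain $\bP_{p_c}$ from $\bP_p$ by keeping each open bond with probability
$p_c/p$. A given path of length at most $2r$ survives with probability at
least $c$, and a geodesic that survives is still a geodesic. So (F2) holds at
$p$ for this $r$, with the bound $C\delta$. Also, the probability that two
sets are joined by an open path of length at most $2r$ is at most $C$ times
their connection probability at $p_c$.

(a) If $\Kcal(0)$ has size at least $s$, then either $\dist(0,x)=r$ for some
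$x$, or a path of length less than $r$ leads to a site $x$ with
$|x|\ge(s-1)/2$. Now use the remarks above and (F1).

(b) If $\dist(x,y)>2r$, reveal the $\dist$-ball of radius $r$ around $x$. The
ball around $y$ lies in its complement, where nothing has been revealed. Two
applications of (F2) bound this case by $C\delta^2$. Otherwise, take an open
path of length at most $2r$ from $x$ to $y$, and let $w$ be the last site at
which the long path from $x$ meets it. Then $w$ is joined to $x$ and to $y$ by
paths of length at most $2r$, and to a site at distance at least $r$, and the
three paths are disjoint. By the BK inequality and (a), this has probability
at most $C\delta\,(\tau*\tau)(x-y)$.

(c) Write the configuration as the union of a critical one and an independent
one with parameter at most $2\delta$. Cut a self-avoiding open path at the
bonds that are not open in the first. By the BK inequality the sum is at most
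$\sum_{k\ge0}S^{k+1}(4d\delta)^k$, where
$S=\sum_{|z|\le2L}\tau(z)\le CL^2$.
\qed

\bigskip
The next result is used only for Theorem~\ref{t:main}(II) and (III). Let
$A_n^\pm=\{x\in\Lam_n:\pm x_1\ge n/2\}$.

\begin{prop}\label{p:cross}
There exists $\eps_0\in(0,p_c/2)$ such that, for $\eps\in(0,\eps_0]$ and all
$n$ large enough depending on $\eps$,
\[
\bP_{p_c+\eps}(A_n^-\not\lr A_n^+\text{ in }\Lam_n)
\le\exp(-c\,\eps^{5/2}n^{d-1}).
\]
\end{prop}

\proof
Let $L$ be a large integer and $N=L^{d-6}$. For $v\in\bZ^d$ put
$Q_v=4Lv+\Lam_L$ and $Q_v^+=4Lv+\Lam_{ML}$, where the constant $M\ge5$ is
chosen in Step~2. Let $G\asymp\tau$ be the Green function of simple random
walk. A finite set $R$ carries an equilibrium measure $\nu_R$, of total mass
$\Cp(R)$, and $(G*\nu_R)(x)$ is the probability that the walk from $x$ hits
$R$. Say that a set $R$ \emph{fills} $v$ if $\Cp(R\cap Q_v)\ge\eta L^{d-2}$.
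The constant $\eta>0$ is chosen in Step~1, small enough that $Q_v$ fills $v$.

\smallskip\noindent
\emph{Step 1: random targets.}
Start $N$ independent simple random walks at uniform points of
$4Lv+\Lam_{L/2}$. Let $B=(b_i)$ list the first $T=\lceil c_0L^2\rceil$
positions of each walk. Here $c_0$ is so small that a given walk leaves $Q_v$
in this time with probability at most $1/4$. Put
$D(B)=\sum_{i,j}\br{b_i-b_j}^{4-d}$. Two positions of one walk at time lag $k$
contribute at most $C(1+k)^{(4-d)/2}$ to $\bE D(B)$, which is summable since
$d>6$. Two positions of different walks contribute at most $CL^{4-d}$. Hence
\[
\bE D(B)\le CNT+CN^2T^2L^{4-d}\le C_0L^{d-4}.
\]
Call a sequence $B$ of $NT$ points a \emph{target} for $v$ if it lies in $Q_v$
and $D(B)\le8C_0L^{d-4}$.

Suppose that $R$ does not fill $v$. A given walk hits $R\cap Q_v$ with
probability at most $CL^{2-d}\Cp(R\cap Q_v)\le C\eta$, which is at most $1/4$
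for small $\eta$. So with probability at least $2^{-N}$, all the walks stay in
$Q_v\setminus R$. Given this event they are independent, and each has density
at most $2$ with respect to its original law. The conditional mean of $D(B)$
is thus at most $4C_0L^{d-4}$. By Markov's inequality,
\begin{equation}\label{e:target}
\bP(B\text{ is a target for }v\text{ and }B\cap R=\emptyset)\ge2^{-N-1}.
\end{equation}

\smallskip\noindent
\emph{Step 2: connecting to a target.}
Let $v'$ be a neighbour of $v$, let $B$ be a target for $v'$, and let
$z\in Q_v$. Then $2L\le|z-b_i|\le6L$ for all $i$. Under $\bP_{p_c}$, the
number $X$ of indices $i$ with $z\lr b_i$ has mean at least $cL^{-2}$. By
(F3),
\[
\bE X^2\le\sum_w\tau(z-w)\Big(\sum_i\tau(w-b_i)\Big)^2 .
\]
The terms with $|w-z|\ge L$ sum to at most $CL^{2-d}D(B)\le CL^{-2}$. For
$|w-z|<L$ the inner sum is at most $CL^{-2}$, so these terms also sum to at
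most $CL^{-2}$. Thus $\bP_{p_c}(z\lr B)\ge cL^{-2}$. By (F1), the cluster of
$z$ leaves $Q_v^+$ with probability at most $C(ML)^{-2}$. For $M$ large we get
\begin{equation}\label{e:hit}
\bP_{p_c}(z\lr B\text{ in }Q_v^+)\ge cL^{-2}.
\end{equation}

\smallskip\noindent
\emph{Step 3: one trial.}
Let $\omega$ be critical percolation on $\Lam_n$. We grow a set $R$, which is
initially the union of the $\omega$-clusters meeting $A_n^-$. A \emph{trial}
at $v$, where $Q_v^+\subset\Lam_n$, goes as follows. Let $E_v$ be the set of
bonds in $Q_v^+$. Sample a Poisson number, with mean $KL^{-2}|E_v|$, of
independent uniform elements of $E_v$, and examine them in turn. Whenever the
examined bond has exactly one endpoint in $R$, add the $\omega$-cluster of its
other endpoint to $R$. At every moment, given the past, the bonds not touching
$R$ are still distributed as critical percolation.

Suppose that $R$ fills $v$ when the trial begins, and fix a target $B$ for a
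neighbour $v'$. While $R\cap B=\emptyset$, put
\[
\varphi=\sum_{\{x,y\}\in E_v:\ x\notin R,\ y\in R}
\bP_{p_c}(x\lr B\text{ in }Q_v^+\setminus R).
\]
The next bond makes $R$ meet $B$ with conditional probability at least
$\varphi/|E_v|$. To bound $\varphi$, let $z\in R\cap Q_v$, and cut an open
path from $B$ to $z$ at its first entrance to $R$. The BK inequality gives
\[
\bP_{p_c}(z\lr B\text{ in }Q_v^+)\le
\sum_{\{x,y\}\in E_v:\ x\notin R,\ y\in R}
\bP_{p_c}(x\lr B\text{ in }Q_v^+\setminus R)\,\tau(y-z).
\]
Integrate over $z$ against $\nu_{R\cap Q_v}$. Since
$\tau*\nu_{R\cap Q_v}\le C$, \eqref{e:hit} yields $\varphi\ge cL^{d-4}$. So
$R$ misses $B$ at the end of the trial with probability at most $e^{-cKN}$.

Now take $B$ random as in Step~1, independent of everything else. By
\eqref{e:target}, the probability that $R$ does not fill $v'$ at the end is at
most $2^{N+1}e^{-cKN}$. We fix $K$ so large that this is at most $e^{-N}$.

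\smallskip\noindent
\emph{Step 4: renormalization.}
Let $m=\lfloor n/(6L)\rfloor$. For large $n$ and $v\in\Lam_m$ we have
$Q_v^+\subset\Lam_n$, and $Q_v\subset A_n^\pm$ if $v_1=\pm m$. Declare the
sites of $\Lam_m$ with $v_1=-m$ to be reached. As long as some untried bond of
$\Lam_m$ joins a reached site $v$ to an unreached site $v'$, try it by running
a trial at $v$. Declare $v'$ reached if $R$ then fills $v'$.

Each bond is tried at most once. By Step~3, the reached set therefore
dominates the set of sites connected to $\{v_1=-m\}$ in bond percolation on
$\Lam_m$ with parameter $1-e^{-N}$. The box $\Lam_m$ contains $(2m+1)^{d-2}$
disjoint planar squares that join its two faces. By planar duality, each of
them has no crossing with probability at most
$2m\sum_{k>2m}(3e^{-N})^k\le e^{-Nm}$. Hence $R$ meets $A_n^+$, except with
probability at most $\exp(-Nm^{d-1})\le\exp(-cL^{-5}n^{d-1})$.

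We may sample the lists of bonds in advance, with $2d$ lists for each $v$.
Each bond of $\Lam_n$ belongs to a bounded number of the sets $E_v$, so it is
listed with probability at most $CL^{-2}$, independently of the other bonds.
Thus $R$ is connected to $A_n^-$ in a percolation with parameter at most
$p_c+CL^{-2}$. Taking $L=\lceil(C/\eps)^{1/2}\rceil$ completes the proof.
\qed

\subsection{Proof of Theorem~\ref{t:main}(I)}\label{s:upper}

We first note that a test function need not be stationary.

\begin{lemma}\label{l:test}
Let $(u(x))_{x\in\bZ^d}$ be measurable functions of the conductances with
$\sup_x\bE(u(x)-x_1)^2<\infty$. If $\bE[a_e(\nabla_eu)^2]\le A$ for every bond
$e$, then $\sigma\le dA$.
\end{lemma}

\proof
Write $a_i=a_{\{0,\mathbf e_i\}}$. In $L^2(\bP)^d$, let $w$ be the component
of $(\sqrt{a_1},0,\dots,0)$ orthogonal to all the vectors
$(\sqrt{a_i}\,(f(\mathbf e_i)-f(0)))_{i\le d}$, with $f$ a stationary field.
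Then $\sigma=\sum_i\bE w_i^2=\bE[\sqrt{a_1}\,w_1]$. The translates of
$\sqrt{a_i}\,w_i$ form a stationary, square-integrable flow $(j_e)$, and the
orthogonality says that it is divergence free. So the sum of
$j_e\nabla_e(u-x_1)$ over the bonds of $\Lam_n$ reduces to $O(n^{d-1})$
boundary terms, each with bounded expectation. By the Cauchy--Schwarz
inequality,
\[
\sigma=\lim_{n\to\infty}\frac1{|\Lam_n|}\,\bE\sum_{e\subset\Lam_n}j_e\nabla_eu
\le\sqrt\sigma\,\sqrt{dA}. \qquad\qed
\]

\medskip\noindent
\emph{Proof of Theorem~\ref{t:main}(I).}
If $a$ is replaced by $a+m$ with $m>0$, then $\sigma$ does not decrease, and
the corresponding integral tends to $I$ as $m\downarrow0$. So we may assume
that $a>0$ almost surely. Then $g_*>0$ and $\phi(g_*)=0$.

\smallskip\noindent
\emph{Step 1: scales.}
Put $H(t)=(1+t^2/a)^{-3/2}$, and for $k\ge0$ define
\[
t_k=2^{-k}\sqrt{g_*},\qquad p_k=\bE H(t_k),\qquad \eps=p_c-p_0 .
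\]
Let $X=g_*/a$. Since $\bE(1+X)^{-1/2}=p_c$, we have
$\eps=\bE[X(1+X)^{-3/2}]>0$. For $g\le g_*/4$,
\[
\phi(g)\ge\bE\big[(1+X/4)^{-1/2}-(1+X)^{-1/2}\big]\ge\tfrac38\eps ,
\]
and therefore $\eps^2g_*\le CI$. The derivative of $t(1+t^2/a)^{-1/2}$ is
$H(t)$. Hence
\[
Y(t):=t\,(\phi(t^2)+\eps)=\int_0^t(\bE H(s)-p_0)\,ds ,
\]
and $Y$ is increasing and concave on $[0,t_0]$. Put $Y_k=Y(t_k)$ and
$\delta_k=Y_k/t_k\le1$. Then $\delta_0=\eps$, and concavity gives
\begin{equation}\label{e:conc}
\begin{gathered}
\tfrac12Y_k\le Y_{k+1}\le Y_k,\qquad \delta_k\le\delta_{k+1}\le2\delta_k,\\
p_k-p_0\le\delta_k,\qquad t_k(p_k-p_0)\le2(Y_k-Y_{k+1}).
\end{gathered}
\end{equation}
Since $Y\ge Y_k/2$ on $[t_{k+1},t_k]$, we also have
\begin{equation}\label{e:sumY}
\sum_{k\ge0}Y_k^2\le C\int_0^{t_0}Y(t)^2\,\frac{dt}t
\le C(I+\eps^2g_*)\le CI .
\end{equation}
In the picture of the introduction, $Y_k^{-2}=\delta_k^{-2}t_k^{-2}$ is volume
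times resistance at scale $k$. The corresponding length is
\[
L_k=\kappa\,\delta_k^{-1/2},\qquad\text{where }
\kappa^2=\min\{\tfrac14,\ c_5,\ (16dC_5)^{-1}\}.
\]
As $p_k\uparrow1$ and $p_0<p_c\le1/2$, there is a finite $k_0$ with
$L_{k_0}\le1$.

Given the conductances, assign to the bonds independent \emph{levels}
$\ell(e)\in\{0,1,\dots\}$, such that $\ell(e)\le k$ with probability
$(1+t_k^2/a_e)^{-3/2}$. The pairs $(a_e,\ell(e))$ are independent and
identically distributed. The set $\omega_k=\{e:\ell(e)\le k\}$ is Bernoulli
percolation with parameter $p_k\le p_c+\delta_k$, and $\omega_0$ is
subcritical.

\smallskip\noindent
\emph{Step 2: a partition.}
We assign the sites to \emph{pieces} in stages, using only the levels. All
choices are made by a fixed enumeration of the finite sets of sites and bonds.
After stage $k$, the unassigned sites will form $\omega_k$-clusters of size
less than $L_k$, which we call \emph{atoms}.

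At stage $0$, each $\omega_0$-cluster of size at least $L_0$ is called a
\emph{core} and starts a new piece. Stage $k\ge1$ has two parts.

(i) Choose a maximal family of disjoint sets, each of which is an
$\omega_k$-connected union of atoms with size in $[L_k,3L_k]$. These are the
cores of stage $k$, and each starts a new piece.

(ii) Consider the components of $\omega_k$ on the sites that are still
unassigned. Each has size less than $L_k$. Indeed, we could otherwise join its
atoms one at a time until the size first reaches $L_k$. The size would then be
at most $L_k+L_{k-1}\le3L_k$, contradicting maximality. If a component is
joined by a bond of $\omega_k$ to a site assigned before (ii), choose one such
bond and \emph{attach} the component to the piece of that site. This bond has
level exactly $k$, since the old atoms are $\omega_{k-1}$-clusters. The other
components are the new atoms.

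All sites are assigned by stage $k_0$. Pieces never merge or split, and an
atom is never divided. After stage $k$, every piece is $\omega_k$-connected and
has size at least $L_k$. Mark one site in each core, let $o(x)$ be the marked
site of the piece of $x$, and let $u(x)$ be the first coordinate of $o(x)$.

\smallskip\noindent
\emph{Step 3: the gradient of $u$.}
A bond of level $0$ has $\nabla_eu=0$. We claim that, for $k\ge1$,
\begin{equation}\label{e:grad}
\bE\big[(\nabla_eu)^2\,\big|\,\ell(e)=k\big]\le\frac C{t_k}\sum_{j=0}^kY_j .
\end{equation}
Let $e=\{x,y\}$ have level $k$, and suppose $\nabla_eu\ne0$. Then $x$ and $y$
are assigned by the end of stage $k$, as they would otherwise lie in one atom,
and they belong to different pieces. Since
$|\nabla_eu|\le1+|x-o(x)|+|y-o(y)|$, it is enough by symmetry to bound the
expectation of $(1+|x-o(x)|)^2$ on this event.

Put $x_0=x$. If $x_{l-1}$ is not in a core, it lies in a component that was
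attached at some stage $i_l$, by a bond from a site $z_l$ of the component to
a site $x_l$. This procedure ends at a site $x_m$, $m\ge0$, in a core. Let $j$
be the stage of this core and $s\ge L_j$ its size. We have
$k\ge i_1>\dots>i_m\ge j\vee1$, and
\[
(1+|x-o(x)|)^2\le(mL_j+s)^2\le4^ms^2 .
\]
The following events occur on disjoint sets of bonds, none of which contains
$e$:
\begin{itemize}
\item for each $l$, $x_{l-1}$ is joined to $z_l$ by $\omega_{i_l}$ inside
$x_{l-1}+\Lam_{L_{i_l}}$;
\item for each $l$, the bond $\{z_l,x_l\}$ has level $i_l$;
\item the $\omega_j$-cluster of $x_m$ has size at least $s$;
\item the $\omega_k$-cluster of $y$ has size at least $L_k$.
\end{itemize}
The last event is witnessed in the piece of $y$, and the others in the piece
of $x$. We apply the BKR inequality to the levels, and sum over all the
choices.

By Lemma~\ref{l:near}(a), the last event has probability at most $C\delta_k$.
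If $j\ge1$, then $s\le3L_j$, and the third event together with the weight
$s^2$ contributes at most $9L_j^2\pi_{p_j}(L_j)\le C$. If $j=0$, we split
according to the dyadic value of $s/L_0$. By (F1), the contribution is at most
\[
\sum_{n\ge0}4^{n+1}L_0^2\,\pi_{p_0}(2^nL_0)
\le C\sum_{n\ge0}e^{-c\kappa2^n}\le C .
\]
An attachment at stage $i$ requires $L_i>1$, and
$\delta_i=\kappa^2L_i^{-2}\le c_5L_i^{-2}$. So Lemma~\ref{l:near}(c) applies.
Summed over $z_l$ and $x_l$, and including its factor $4$, such an attachment
contributes at most
\[
4\cdot C_5L_i^2\cdot2d\,(p_i-p_0)
\le16dC_5\kappa^2\,\frac{Y_i-Y_{i+1}}{Y_i}\le\log\frac{Y_i}{Y_{i+1}},
\]
where we used \eqref{e:conc}. Each stage is used at most once. The sum over
$m$ and $i_1,\dots,i_m$ is therefore at most
\[
\prod_{i=j}^k\Big(1+\log\frac{Y_i}{Y_{i+1}}\Big)
\le\frac{Y_j}{Y_{k+1}}\le\frac{2Y_j}{Y_k}.
\]
Altogether we obtain the bound $C\delta_k\sum_{j\le k}Y_j/Y_k$, which is
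\eqref{e:grad}.

The same procedure, started from any site $x$, has at most $k_0$ steps. It
ends in a core that is either of bounded size, or a subcritical cluster within
a bounded distance of $x$. Hence $\sup_x\bE(u(x)-x_1)^2<\infty$.

\smallskip\noindent
\emph{Step 4: averaging over the levels.}
Let $\bar u$ be the conditional expectation of $u$ given the conductances.
Since $\nabla_eu=0$ when $\ell(e)=0$, the conditional Cauchy--Schwarz
inequality gives
\[
\bE[a_e(\nabla_e\bar u)^2]
\le\bE\big[a_e\,\bP(\ell(e)\ge1\mid a_e)\,(\nabla_eu)^2\big].
\]
Given $\ell(e)$, the conductance $a_e$ is independent of $u$. So the right
side equals $\sum_{k\ge1}\bE[w_k]\,\bE[(\nabla_eu)^2\mid\ell(e)=k]$, where
\[
w_k=a\,\big(1-H(t_0)\big)\big(H(t_k)-H(t_{k-1})\big).
\]
We claim that $w_k\le Ct_k^2\,(H(t_k)-H(t_0))$. This is clear if
$a\le t_k^2$. If $a>t_k^2$, then
\[
a\,(H(t_k)-H(t_{k-1}))\le a\,(1-H(t_{k-1}))\le6t_k^2 .
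\]
In that case we also have
$1-H(t_k)\le\frac32t_k^2/a\le C(H(t_k)-H(2t_k))$, and so
$1-H(t_0)\le C(H(t_k)-H(t_0))$. This proves the claim, and shows that
$\bE w_k\le Ct_k^2(p_k-p_0)$. By \eqref{e:conc}, \eqref{e:grad} and
\eqref{e:sumY},
\[
\bE[a_e(\nabla_e\bar u)^2]\le C\sum_{k\ge1}(Y_k-Y_{k+1})\sum_{j=0}^kY_j
\le C\sum_{j\ge0}Y_j^2\le CI .
\]
Lemma~\ref{l:test}, applied to $\bar u$, completes the proof.
\qed

\subsection{Proof of Theorem~\ref{t:main}(II) and (III)}\label{s:lower}

\emph{Proof of Theorem~\ref{t:main}(II).}
Put $\eps=\eps_0\wedge\frac13(\bE\vartheta(a)-p_c)$ and
$\bar r=\bE[\vartheta(a)/a;a>0]/\bE\vartheta(a)$. It suffices to show that
$\sigma\ge c\,\eps^3/\bar r$.

Let $\omega_0$ and $\xi$ be independent percolations with parameters
$p_c-\eps$ and $\zeta=4\eps/(1-p_c+\eps)$. Their union $\omega$ has parameter
$p_c+3\eps\le\bE\vartheta(a)$. We can therefore couple them with the
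conductances so that, given $(\omega_0,\xi)$, each $a_e$ with $e\in\omega$ has
the law of $a$ biased by $\vartheta(a)$. Then $1/a_e$ has conditional mean
$\bar r$.

Let $n$ be a large multiple of $4$, and let
$W=\{x\in\Lam_n:|x_1|\le n/4\}$. Contract each cluster of $\omega_0$ in
$\Lam_n$ to a point, and join these points by the bonds of $\xi$. Let $\Gamma$
be a largest family of bond-disjoint simple paths in this graph, from clusters
meeting $A_n^-$ to clusters meeting $A_n^+$. We put $\Gamma=\emptyset$ if some
cluster has diameter more than $n/20$. By (F1), the probability of this
exception tends to $0$.

Delete each bond of $\xi$ with probability $1/2$. The union with $\omega_0$
then has parameter $p_c+\eps$. Outside the exceptional event, Menger's theorem
shows that the deletion separates $A_n^-$ from $A_n^+$ with conditional
probability at least $2^{-|\Gamma|}$. By Proposition~\ref{p:cross},
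$\bP(|\Gamma|\le m)\le2^m\exp(-c\eps^{5/2}n^{d-1})+o(1)$ for every $m$. Hence,
for large $n$,
\begin{equation}\label{e:many}
\bE|\Gamma|\ge c\,\eps^{5/2}n^{d-1}.
\end{equation}

Turn each path of $\Gamma$ into a lattice path, by joining its consecutive
bonds with $\omega_0$-geodesics inside the clusters. Let $J(e)$ be the number
of these lattice paths that use $e$. We claim that
\begin{equation}\label{e:energy}
\bE\sum_{e\subset W}J(e)^2\le C\eps^2n^d .
\end{equation}
Let $\Kcal$ be a cluster that meets $W$ and is visited by $m\ge1$ of the
paths. They enter and leave $\Kcal$ by $2m$ distinct bonds $(x,x')$ of $\xi$,
with $x\in\Kcal$ and $x'\notin\Kcal$. Call these bonds the \emph{legs} of
$\Kcal$. Each such $x'$ is connected in $\omega$, outside $\Kcal$, to a site
at distance at least $n/10$.

Inside $\Kcal$ we have $J\le m$, so $\sum_{e\subset\Kcal}J(e)^2$ is at most
$m$ times the total length of the $m$ geodesics. Bound each of these lengths
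by the triangle inequality through the inner endpoint of a leg, and average
over the $2m$ legs. Since $J=1$ on each leg, we find that $\Kcal$ and its legs
contribute at most $\sum(1+\dist(x,y))$ to the sum in \eqref{e:energy}. Here
the sum runs over ordered pairs $(x,x')$, $(y,y')$ of distinct legs, and
$\dist$ is measured in $\Kcal$.

Now fix such a pair of bonds, and condition on the cluster of $x$ together
with its open bonds. The states of the two bonds in $\xi$, and $\omega$
outside the cluster, are independent of this information. Write
$\tau_0=\tau_{p_c-\eps}$. By \eqref{e:geo} and Lemma~\ref{l:near}(b), the left
side of \eqref{e:energy} is at most
\[
Cn^d\zeta^2\sum_z(\tau_0*\tau_0)(z)\big(\eps^2+\eps\br z^{4-d}\big).
\]
The sum is at most $\eps^2\chi(p_c-\eps)^2+C\eps\chi(p_c-\eps)$, because
$\tau*\br\cdot^{4-d}$ is bounded. By (F3) this is at most $C$, which proves
\eqref{e:energy}.

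Let $f$ be a stationary field. Each path crosses $W$, and $u_f$ changes by at
least $n/2-2\|f\|_\infty$ along the crossing. Therefore
\[
\Big(\frac n2-2\|f\|_\infty\Big)\bE|\Gamma|
\le\bE\sum_{e\subset W}J(e)|\nabla_eu_f|
\le\Big(\bar r\,\bE\sum_{e\subset W}J(e)^2\Big)^{1/2}
\big(|\Lam_n|\,\Ecal(f)\big)^{1/2}.
\]
Insert \eqref{e:many} and \eqref{e:energy}, and let $n\to\infty$. This gives
$\Ecal(f)\ge c\,\eps^3/\bar r$.
\qed

\medskip\noindent
\emph{Proof of Theorem~\ref{t:main}(III).}
Let $\psi(g)=\bE[e^{-g/a};a>0]$. Since $I>0$, we have $\bP(a>0)>p_c$. So
$g(\psi(g)-p_c)_+^2$ attains a positive maximum at some $g_0>0$, and there
$-\psi'(g_0)=(\psi(g_0)-p_c)/(2g_0)$. Part (II) with
$\vartheta(v)=e^{-g_0/v}$ shows that $\sigma$ is at least $2c_2$ times this
maximum. Thus $\sigma>0$, and
\[
\psi(g)-p_c\le C\sqrt{\sigma/g}\qquad\text{for all }g>0.
\]
Let $Z$ have density $(\pi z)^{-1/2}e^{-z}$ on $(0,\infty)$, so that
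$\bE e^{-xZ}=(1+x)^{-1/2}$. Then
\[
\phi(g)=\bE[\psi(gZ)-p_c]\le\bE\Big[1\wedge C\sqrt{\sigma/(gZ)}\Big]
\le C\sqrt{\sigma/g}\,\log(2+g/\sigma).
\]
Using also $\phi\le1$ and integrating over $(0,g_*)$, we get
$I\le C\sigma\log^3(2+g_*/\sigma)$. If $R=I/\sigma\ge1$, this implies
$R\le C\log^3(2+g_*/I)+C\log^3R$, and hence $R\le C\log^3(2+g_*/I)$. The same
bound is trivial if $R<1$.
\qed

\subsection{Proof of Proposition~\ref{p:pol}}\label{s:pol}

Put $\eps=(p_c-p)_+\vee\mu^{1/7}$. Since $a\ge\mu$, we have $\sigma\ge\mu$, so
we may assume that $\eps$ is small. By monotonicity, it is enough to prove
that $\sigma\ge c\mu\log(1/\eps)$ when $p=p_c-\eps$. Call a bond open if its
conductance is $1$.

Thinning a critical geodesic and using \eqref{e:geo}, we get
$\tau-\tau_p\le C\eps\,\tau*\tau$. So there is $L\ge2$ of order $\eps^{-1/2}$
such that $\tau_p\ge\tau/2$ on $\Lam_L$. Define
\[
w(y)=\frac{y_1}{|y|^4}1_{\{0<|y|\le L\}},\qquad
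\rho(x)=\sum_yw(y)1_{\{x\lr x+y\}},\qquad
S=\sum_yw(y)y_1\tau_p(y).
\]
Then $S\ge c\log L$, and $\bE\rho(0)=0$ because $w$ is odd. Let $f$ be a
stationary field and $u=u_f$. By stationarity and the oddness of $w$,
\begin{equation}\label{e:ident}
S=\bE\sum_yw(y)\big(u(y)-u(0)\big)1_{\{0\lr y\}}+2\,\bE[f(0)\rho(0)].
\end{equation}

The first term on the right is at most the mean of $|\Kcal(0)|$ times the sum
of $|\nabla_eu|$ over the open bonds of $\Kcal(0)$. By stationarity, the
Cauchy--Schwarz inequality and (F3), it is at most
\begin{equation}\label{e:first}
\big(d\,\bE|\Kcal(0)|^4\big)^{1/2}\Ecal(f)^{1/2}
\le C\big(\eps^{-7}\Ecal(f)\big)^{1/2}\le C\big(\Ecal(f)/\mu\big)^{1/2}.
\end{equation}

For the second term, let $\Delta$ be the lattice Laplacian and
$\rho_\lam=(\lam-\Delta)^{-1}\rho$ for $\lam>0$. Write $\|\nabla f\|^2$ for
$\sum_i\bE(f(\mathbf e_i)-f(0))^2$. Summation by parts and the Cauchy--Schwarz
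inequality give
\[
\big(\bE[f(0)\rho(0)]\big)^2\le
\big(\lam\,\bE f(0)^2+\|\nabla f\|^2\big)\,\bE[\rho(0)\rho_\lam(0)].
\]
The increments of $f$ have mean zero and $a\ge\mu$, so
$\|\nabla f\|^2\le\Ecal(f)/\mu$. The kernel of $(\lam-\Delta)^{-1}$ is at most
$C\tau$. Letting $\lam\downarrow0$, we obtain
\begin{equation}\label{e:second}
\big(\bE[f(0)\rho(0)]\big)^2\le C\,\frac{\Ecal(f)}\mu\,\Sigma,\qquad
\Sigma=\sum_x\tau(x)\,\big|\bE[\rho(0)\rho(x)]\big| .
\end{equation}

It remains to show that $\Sigma\le C\log L$. By the Harris and BK
inequalities, the covariance of $1_{\{0\lr y\}}$ and $1_{\{x\lr x'\}}$ lies
between $0$ and the probability that all four sites are connected. We bound
this probability by (F3), and sum over $y$ and $x'$. Put $h=|w|*\tau$, and
note that
\[
h(z)\le C\min\{\br z^{-1},\ L\br z^{-2}\}.
\]
The three trees give $\Sigma\le\Sigma_1+\Sigma_2+\Sigma_3$, where
\begin{align*}
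\Sigma_1&=\sum_{x,z,z'}\tau(x)\tau(z)\tau(z-z')\tau(x-z')\,h(z)h(x-z'),\\
\Sigma_2&=\sum_{x,z,z'}\tau(x)\tau(z)\tau(z-z')\tau(x-z)\,h(z')h(x-z'),\\
\Sigma_3&=\sum_{x,z,z'}\tau(x)\tau(z)\tau(z-z')\tau(x-z')\,h(z')h(x-z).
\end{align*}
Since $\tau h\le C\br\cdot^{1-d}$ and $d>6$,
\[
\Sigma_1=\sum_z\big((\tau h)*\tau\big)(z)^2\le C\sum_z\br z^{6-2d}\le C .
\]
In the other two sums, bound the product of the two factors $h$ by the mean of
their squares. This gives
\[
\Sigma_3\le\sum_zh(z)^2(\tau*\tau)(z)^2\le C,\qquad
\Sigma_2\le(\tau*\tau*\tau)(0)\,\sup_z(\tau*h^2)(z).
\]
If $\alpha,\beta\ge0$ are non-increasing functions of $|z|$, then
$\alpha*\beta\le2\sum_z\alpha(z)\beta(z)$. Hence
\[
\Sigma_2\le C\sum_z\br z^{2-d}\min\{\br z^{-2},L^2\br z^{-4}\}\le C\log L .
\]
Now \eqref{e:ident}--\eqref{e:second} give
$\log L\le C(\Ecal(f)\log L/\mu)^{1/2}$. Thus
$\Ecal(f)\ge c\mu\log L\ge c\mu\log(1/\eps)$ for every $f$.
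\qed

\end{document}
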